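\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\newtheorem*{thmIII}{Theorem III}
\newtheorem*{thmIV}{Theorem IV}
\newtheorem*{thmV}{Theorem V}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Shears and uniform perfectness]
{Shears and the uniform perfectness \\ of diffeomorphism groups}
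\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorems of Fukui, Rybicki and Yagasaki on uniform
perfectness, boundedness and uniform simplicity for diffeomorphism groups of
compact and of open manifolds. General position is applied to one shear at a
time, not to the track of an isotopy. One argument covers all dimensions
$n\geq 3$, including $n=4$, and gives bounds which do not depend on the manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

Let $M$ be a smooth $n$-manifold without boundary. We write $\Diff^r(M)_0$ for
the group of $C^r$ diffeomorphisms isotopic to the identity, and
$\Diff^r_c(M)_0$ for the subgroup of those for which the isotopy can be chosen
with compact support. For a compact manifold $W$, isotopies which are trivial
near $\partial W$ define the group
$\Diff^r(W,\partial)_0\cong\Diff^r_c(\Int W)_0$. Thurston \cite{Th} and Mather
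\cite{Ma} proved that $\Diff^r_c(M)_0$ is perfect when
\[
 1\leq r\leq\infty,\qquad r\neq n+1 .
\]
\emph{We assume this condition on $r$ throughout the paper.}

The commutator length $cl\,f$ of an element $f$ of a group $G$ is the least
number of commutators with product $f$. Its supremum is denoted by $cld\,G$, and
$G$ is \emph{uniformly perfect} if $cld\,G<\infty$. Similarly, $\nu_g(f)$ is the
least number of conjugates of $g^{\pm1}$ with product $f$, and $G$ is
\emph{uniformly simple} if $\nu_g(f)$ is bounded independently of $f$ and of
$g\neq e$. Finally, $G$ is \emph{bounded} if all conjugation-invariant norms on
$G$ are bounded.

For closed manifolds these properties were established by Burago, Ivanov and
Polterovich and by Tsuboi.

\begin{thmA}[\cite{BIP,Ts08,Ts09,Ts12}]
If $M$ is a closed connected $n$-manifold and $n\neq2,4$, then $\Diff^r(M)_0$ is
uniformly perfect and uniformly simple.
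\end{thmA}

The conclusion fails for surfaces of positive genus (\cite{BHW}; see also
\cite{Bo}). Fukui, Rybicki and Yagasaki extended Theorem~A to compact manifolds
with boundary and to open manifolds. Their results may be summarized as follows.

\begin{thmB}[{\cite[Theorems I--VI]{FRY}}] \mbox{}
\begin{enumerate}
\item If $n$ is odd, then $cld\,\Diff^r(W,\partial)_0\leq4$,
$cld\,\Diff^r_c(M)_0\leq4$ and $cld\,\Diff^r(M)_0\leq8$.
\item If $n=2m$ and $M$ has a handle decomposition without $m$-handles, then
$cld\,\Diff^r_c(M)_0\leq3$ and $cld\,\Diff^r(M)_0\leq6$.
\item If $n=2m\geq6$, then $cld\,\Diff^r(W,\partial)_0\leq2k+7$, where $k$ counts
$m$-simplices in a triangulation. The groups $\Diff^r_c(M)_0$ and $\Diff^r(M)_0$
are uniformly perfect for three classes of $M$: those with $k$ suitably
displaceable $m$-handles (bounds $2k+7$ and $2k+10$), coverings of closed
manifolds with $k$ $m$-simplices (bounds $2k+7$ and $4k+14$), and certain
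infinite sums.
\item For connected manifolds as in $(1)$--$(3)$, the compactly supported groups
are uniformly simple and $\Diff^r(M)_0$ is bounded.
\item In every dimension, $\Diff^r(\Int W)_0$ inherits uniform perfectness and
boundedness from $\Diff^r(W,\partial)_0$, with the estimate in Theorem~{\rm III}
below.
\end{enumerate}
\end{thmB}

The proofs of Theorems A and B follow a skeleton of $M$ along an isotopy and
remove the intersections of its track with the dual skeleton. In odd dimensions
this is done by pushing along arcs or trees. In even dimensions it takes the
Whitney trick and an induction over the middle-dimensional cells.

In this paper we dispense with both constructions, and prove Theorem~B in the
following stronger form. Put $d(n)=4$ for $n\neq4$ and $d(4)=5$.

\begin{thmI}[Theorems \ref{thm_cpt}, \ref{thm_open}]
Suppose $n\neq2$.
\begin{enumerate}
\item Every compact $n$-manifold $W$, possibly with boundary, satisfies
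$cld\,\Diff^r(W,\partial)_0\leq d(n)$.
\item Every open $n$-manifold $M$ satisfies $cld\,\Diff^r_c(M)_0\leq d(n)$ and
$cld\,\Diff^r(M)_0\leq2d(n)$.
\end{enumerate}
\end{thmI}

\begin{thmII}[Theorems \ref{thm_cpt}, \ref{thm_open}]
Suppose $n=2m\geq2$ and $M$ is an $n$-manifold without boundary which has a
handle decomposition without $m$-handles. Then $cld\,\Diff^r_c(M)_0\leq3$ and
$cld\,\Diff^r(M)_0\leq6$.
\end{thmII}

\begin{thmIII}[Theorem \ref{thm_open}]
For a compact manifold $W$ of any dimension with nonempty boundary,
\[
 cld\,\Diff^r(\Int W)_0\leq\max\{cld\,\Diff^r(W,\partial)_0,\,2\}+2 .
\]
\end{thmIII}

\begin{thmIV}[Section \ref{sec_nu}]
Suppose $M$ is an $n$-manifold without boundary, and either $n\neq2$ or $M$ is as
in Theorem~{\rm II}.
\begin{enumerate}
\item If $M$ is connected, then $\Diff^r_c(M)_0$ is uniformly simple. In
particular, so is $\Diff^r(W,\partial)_0$ for every compact connected $W$ of
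dimension $\neq2$.
\item If $M$ is open, then $\Diff^r(M)_0$ is bounded.
\end{enumerate}
In addition, for a compact manifold $W$ of any dimension with nonempty boundary:
\begin{enumerate}
\item[(3)] If $\Diff^r(W,\partial)_0$ is bounded, then so is $\Diff^r(\Int W)_0$.
\end{enumerate}
\end{thmIV}

These statements contain Theorems I--VI of \cite{FRY}. In particular,
Theorem~I replaces the bounds in Theorem~B\,(3) by $4$ and $8$ and removes the
hypotheses on the manifold. We know of no earlier proof for general
$4$-manifolds, which are also excluded in the later paper \cite{FY}. The body of
\cite{FRY} has further numerical estimates, for $\nu_g$ and for commutators
supported in balls. Our bounds for these two quantities depend only on $n$, but
we have not optimized them, and in some cases, such as odd $n$, those of
\cite{FRY} are smaller.

The new ingredient is the following factorization, in which $\dim$ has the
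meaning fixed in Section~\ref{subsec_not}.

\begin{thmV}[Section \ref{subsec_fact}]
Suppose $M$ is an $n$-manifold without boundary, $P$ is a closed subset of $M$
with $\dim P\leq p$, and $k\geq2$ is an integer such that
\begin{equation}\label{eq_count}
 kp<(k-1)(n-1).
\end{equation}
Then every $f\in\Diff^r_c(M)_0$ is a product of $k$ elements, each of which is
conjugate in $\Diff^r_c(M)_0$ to an element of $\Diff^r_c(M-P)_0$.
\end{thmV}

The group is generated by shears, that is, by diffeomorphisms which move points
along parallel lines in a chart. Inequality \eqref{eq_count} says that no such
line meets all of $k$ generic copies of $P$. A partition of unity on the space of
lines then cuts a shear into $k$ pieces, the $i$-th of which misses the $i$-th
copy. So each of the $k$ factors of $f$ can absorb one piece, and multiplying by
a shear never creates a new factor.

The other ingredients are known, and we indicate their sources. Decomposing a
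small diffeomorphism into shears is classical; it was used to prove perfectness
by Haller and Teichmann \cite{HT}, and later in \cite{HRT,Mann}. Compressing
toward a low-dimensional skeleton and displacing it, so as to write a
diffeomorphism as two commutators, goes back to \cite{BIP,Ts08}. Passing one of
these commutators on to the next factor is a device of \cite{FRY}, where the
resulting constants for closed manifolds are attributed to Tsuboi. Our treatment
of non-compact supports follows \cite[\S\S2.5, 6.1]{FRY} (cf.\ \cite{Ry}), and
that of $\nu_g$ follows \cite{BIP,Ts09}. All these arguments are given below. We
quote only the classical results in Fact~\ref{fact}.

The plan of the paper is as follows. Section 2 contains the notation and the
standard estimates. In Section 3 we prove Theorem~V and construct the set $P$.
Section 4 treats the commutator length, first with compact support and then on
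open manifolds. Section 5 treats boundedness and uniform simplicity.

\section{Preliminaries}

\subsection{Notations and classical facts}\label{subsec_not} \mbox{}

Manifolds are $\sigma$-compact and of class $C^\infty$, and an open manifold is a
non-compact one without boundary. From now on $M$ is an $n$-manifold without
boundary, $n\geq1$. We put $b^a=aba^{-1}$, $[a,b]=aba^{-1}b^{-1}$ and
\[
 G(M):=\Diff^r_c(M)_0 .
\]
For an open set $U\subset M$, extension by the identity makes $G(U)$ a subgroup
of $G(M)$, and $G(U)^g=G(g(U))$. Each element of $G(U)$ lies in $G(U')$ for some
open set $U'$ with compact closure in $U$. If $\{U_\alpha\}$ is a locally finite
disjoint family of open sets, then the full product $\prod_\alpha G(U_\alpha)$ is
a subgroup of $\Diff^r(M)_0$.

A \emph{ball} is an open set which is $C^r$ diffeomorphic to $\R^n$, and
$\cB_f(M)$ is the collection of finite disjoint unions of balls in $M$. We write
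$\dim A\leq p$ if $A$ is a union of countably many $C^1$ submanifolds of
dimension at most $p$. Our general position arguments use only that a $C^1$ map
from a manifold of dimension $<N$ to $\R^N$ has an image of measure zero.

Handle decompositions are locally finite. They start from the empty set, the
handles are attached in order of index, and handles of equal index are disjoint.

\begin{fact}\label{fact} \mbox{}
\begin{enumerate}
\item (Fragmentation, cf.\ \cite[Ch.~2]{Ba}.) Let open sets $U_0,\dots,U_l$ cover
a compact set $K\subset M$. Then every $C^r$ diffeomorphism which is supported in
$K$ and sufficiently $C^1$-close to $\id$ lies in $G(U_0)\cdots G(U_l)$. Hence
$G(M)$ is generated by the subgroups $G(B)$, where $B$ runs over the balls.
\item (Perfectness \cite{Th,Ma,Ep}.) The group $G(\R^n)$ is perfect.
\item (Isotopy extension \cite{Pa}, \cite[Ch.~8]{Hi}.) Let $F_t$ be a $C^r$
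isotopy of $M$ with $F_0=\id$, let $A$ be compact, and let $U$ be an open set
containing $\bigcup_tF_t(A)$. Then some $C^r$ isotopy from $\id$ with compact
support in $U$ agrees with $F_t$ on a fixed neighborhood of $A$.
\item (Morse functions \cite[\S\S2--4]{Mi}.) Every compact $n$-manifold $W$ has a
handle decomposition. For any such decomposition there is a Morse function
$\mu:W\to[0,n+1]$ with $\mu^{-1}(n+1)=\partial W$ whose critical points
correspond to the handles, a handle of index $\lambda$ giving a critical point of
index $\lambda$ and value $\lambda$.
\end{enumerate}
\end{fact}

We also use two elementary observations.
\begin{itemize}
\item[(B1)] A compact subset of $M$ is covered by $n+1$ members of $\cB_f(M)$.
Indeed, it lies in a compact $n$-submanifold; enlarge the handles of the latter
slightly and group them by index.
\item[(B2)] If $M$ is connected and $D\in\cB_f(M)$, then $G(M)$ can move any
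compact subset of $D$ into any nonempty open set $E$. Indeed, contract each ball
toward its center, and then move the finitely many centers into $E$.
\end{itemize}

\subsection{Commutator length with support in balls} \mbox{}

For $f\in G(M)$, let $clb\,f$ be the least number of factors in an expression of
$f$ as a product of commutators $[x,y]$, each with $x,y\in G(D)$ for some
$D\in\cB_f(M)$. By Fact~\ref{fact}\,(1), (2) this is a finite
conjugation-invariant norm on $G(M)$.

For $f\in\Diff^r(M)_0$ we define $clb^d f\leq\infty$ in the same way, allowing
$x,y\in\prod_\alpha G(B_\alpha)$ for a locally finite disjoint family of balls
$B_\alpha$. The suprema of these two functions are denoted by $clbd$ and
$clb^dd$. Commutators in a product group are computed factor by factor. Hence
every $f\in\prod_\alpha G(U_\alpha)$ satisfies, in $\Diff^r(M)_0$,
\begin{equation}\label{eq_glue}
 cl\,f\leq\sup_\alpha\, cld\,G(U_\alpha),\qquad
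 clb^df\leq\sup_\alpha\, clbd\,G(U_\alpha).
\end{equation}

\subsection{Thin sets and the basic estimate} \mbox{}

\begin{defn}\label{def_thin}
An open set $O\subset M$ is \emph{thin in $M$} if for every compact $K\subset O$
and every $l\geq1$ there is $\phi\in G(M)$ such that
\begin{itemize}
\item[(a)] $K,\phi(K),\dots,\phi^l(K)$ are pairwise disjoint, and
\item[(b)] $\phi\in G(D_0)\cdots G(D_n)$ for some $D_0,\dots,D_n\in\cB_f(M)$.
\end{itemize}
\end{defn}

Condition (b) is invariant under conjugation, so $G(M)$ takes thin sets to thin
sets. This condition is needed only for the estimates of $clb$.

\begin{lem}\label{lem_thin}
Suppose $O\subset M$ is open, $Q\subset M$ is compact, and $G(M)$ can move every
compact subset of $O$ into every neighborhood of $Q$. Then $O$ is thin in $M$ in
each of the following cases:
\[
 \text{\rm (1) }\ \dim Q<n/2;\qquad\quad
 \text{\rm (2) }\ M=N\times\R\ \text{ and }\ Q=N\times\{0\}.
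\]
In particular, a finite disjoint union of balls is thin in itself, and so is
$N\times\R$ for a closed manifold $N$.
\end{lem}

\begin{proof}
Fix $K$ and $l$. We first find diffeomorphisms $\phi$, supported in a fixed
compact set and arbitrarily $C^1$-close to $\id$, such that
$\phi^i(Q)\cap Q=\emptyset$ for $1\leq i\leq l$. In case (2), flow for a short
time along a compactly supported vector field which equals $\partial/\partial t$
near $Q$.

In case (1), take smooth compactly supported vector fields $X_1,\dots,X_q$ which
span $T_xM$ at each $x\in Q$. For $v\in\R^q$ let $\phi_v$ be the time-one map of
$\sum v_jX_j$. There is $\varepsilon>0$ such that $v\mapsto\phi_v(x)$ is a
submersion on $\{|v|<\varepsilon\}$ for every $x\in Q$. If $S,S'$ are two of the
submanifolds which make up $Q$, then
\[
 \{(v,x)\mid |v|<\varepsilon,\ x\in S,\ \phi_v(x)\in S'\}
\]
is a $C^1$ manifold of dimension $q+\dim S+\dim S'-n<q$. So
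$\phi_v(Q)\cap Q=\emptyset$ for almost all $v$ with $|v|<\varepsilon$. Since
$\phi_v^{\,i}=\phi_{iv}$, we may take $\phi=\phi_v$ for almost any $v$ with
$|v|<\varepsilon/l$.

In both cases $\phi$ satisfies (b), by (B1) and Fact~\ref{fact}\,(1). Choose a
neighborhood $V$ of $Q$ such that $V,\phi(V),\dots,\phi^l(V)$ are pairwise
disjoint, and $\psi\in G(M)$ with $\psi(K)\subset V$. Then $\psi^{-1}\phi\psi$
satisfies (a) and (b).
\end{proof}

\begin{lem}\label{lem_basic}
Suppose $f=a_1\cdots a_k$ with $a_i\in G(M-P_i)$, where each $P_i$ is closed and
nowhere dense and $M-P_i$ is thin in $M$. Then, in $G(M)$,
\[
 cl\,f\leq k+1,\qquad clb\,f\leq4k(n+1)+1 .
\]
\end{lem}

\begin{proof}
(1) Let $O$ be thin, let $a\in G(O)$, and let $L\subset M$ be closed and nowhere
dense. We claim that
\begin{equation}\label{eq_two}
 a=[h,\phi]\,[x,y],
\end{equation}
where $h\in G(M)$, $\phi$ satisfies (b), and $x,y\in G(D)$ for some
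$D\in\cB_f(M-L)$.

Take an open set $U$ with compact closure in $O$ such that $a\in G(U)$. By
Fact~\ref{fact}\,(1), (2) we have $a=c_1\cdots c_l$, where $c_i=[x_i,y_i]$ and
$x_i,y_i\in G(B_i)$ for some balls $B_i\subset U$. Choose $\phi$ for
$K=\overline U$ and this $l$. Put $h_i=c_{i+1}\cdots c_l$, so that $h_0=a$ and
$h_l=\id$, and put
\[
 h=\prod_{i=0}^{l-1}h_i^{\phi^i},\qquad
 x=\prod_{i=1}^{l}x_i^{\phi^i},\qquad
 y=\prod_{i=1}^{l}y_i^{\phi^i}.
\]
The sets $\phi^i(U)$, $0\leq i\leq l$, are disjoint, so we may compute on each of
them separately. The map $[h,\phi]=h\,(h^{\phi})^{-1}$ equals $a$ on $U$. On
$\phi^i(U)$, $1\leq i\leq l$, it equals
$(h_ih_{i-1}^{-1})^{\phi^i}=(c_i^{-1})^{\phi^i}$. Elsewhere it is the identity.
Thus $[h,\phi]=a\,[x,y]^{-1}$, which is \eqref{eq_two}.

So far $x,y\in G(D')$ for $D'=\bigcup_{i=1}^l\phi^i(B_i)$. In each ball of $D'$
choose a smaller ball disjoint from $L$, and let $D$ be the union of these. By
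(B2), applied in each ball of $D'$, there is $\theta\in G(D')$ with
$x^\theta,y^\theta\in G(D)$. Since $D'\cap U=\emptyset$, we have $a^\theta=a$.
Conjugating \eqref{eq_two} by $\theta$ proves the claim.

(2) Apply the claim to $a_1$ with $L=P_2$. The commutator $[x,y]$ lies in
$G(M-P_2)$, so we can apply the claim to $[x,y]a_2$ with $L=P_3$, and so on. At
the last step take $L=\emptyset$. The result is
\[
 f=[h^{(1)},\phi_1]\cdots[h^{(k)},\phi_k]\,c,
\]
where each $\phi_i$ satisfies (b) and $clb\,c\leq1$. Hence $cl\,f\leq k+1$.

(3) Each $D\in\cB_f(M)$ is thin in itself. Applying (2) to the manifold $D$, with
$k=1$ and $P_1=\emptyset$, we get
\begin{equation}\label{eq_ball}
 cld\,G(D)\leq2 .
\end{equation}
So $clb\,\phi_i\leq2(n+1)$ by (b). Since $[h,\phi]=\phi^h\phi^{-1}$, it follows
that $clb\,f\leq4k(n+1)+1$.
\end{proof}

\subsection{Factorization of isotopies on open manifolds} \mbox{}

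Let $M$ be open. An \emph{exhaustion} of $M$ is a sequence of compact
$n$-submanifolds $M_i$ $(i\geq1)$ with union $M$ such that
$M_i\subset\Int M_{i+1}$. We set $M_0=\emptyset$. A \emph{system of shells} is a
sequence of open sets
\[
 U_\alpha=\Int M_{j_\alpha}-M_{i_\alpha}\quad(\alpha\geq0),\qquad
 0\leq i_0<j_0<i_1<j_1<\cdots .
\]
Such a family is disjoint and locally finite.

\begin{lem}\label{lem_shell}
Fix an exhaustion of $M$. Every $f\in\Diff^r(M)_0$ can be written as $f=gh$ with
$g\in\prod G(U_\alpha)$ and $h\in\prod G(V_\alpha)$, where $\{U_\alpha\}$ and
$\{V_\alpha\}$ are systems of shells and all $V_\alpha$ are disjoint from $M_1$.
\end{lem}

\begin{proof}
Let $F_t$ be an isotopy from $\id$ to $f$. Choose a subsequence $N_1,N_2,\dots$
of the exhaustion such that $F_t^{\pm1}(N_i)\subset\Int N_{i+1}$ for all $i$ and
$t$. With $N_{-1}=N_0=\emptyset$, put
\begin{gather*}
 A_\alpha=N_{4\alpha+1}-\Int N_{4\alpha},\\
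 U_\alpha=\Int N_{4\alpha+2}-N_{4\alpha-1},\qquad
 V_\alpha=\Int N_{4\alpha+4}-N_{4\alpha+1}.
\end{gather*}
Then $F_t(A_\alpha)\subset U_\alpha$ for all $t$. By Fact~\ref{fact}\,(3) there
is an isotopy with compact support in $U_\alpha$ which agrees with $F_t$ near
$A_\alpha$. Let $E_t$ be the product of these isotopies over all $\alpha$. The
isotopy $E_t^{-1}F_t$ is the identity near
$\bigcup A_\alpha=M-\bigcup V_\alpha$, so it restricts to a compactly supported
isotopy of each $V_\alpha$. Take $g=E_1$ and $h=E_1^{-1}f$.
\end{proof}

\section{Shears and skeletons}

\subsection{Shears} \mbox{}

A $C^r$ diffeomorphism $s$ of $M$ is a \emph{shear} if it has compact support in
a ball $B$ and, in some $C^r$ coordinates $B=\R^{n-1}\times\R$, has the form
\[
 s(x,y)=(x,u(x,y)).
\]
Necessarily $\partial u/\partial y>0$. For any smooth function
$\lambda:\R^{n-1}\to[0,1]$, the formula
\[
 s[\lambda](x,y):=\big(x,\ (1-\lambda(x))\,y+\lambda(x)\,u(x,y)\big)
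\]
therefore defines a shear with support in $\supp s$. Taking $\lambda$ constant
shows that $s\in G(M)$. The inverse of a shear is a shear.

\begin{lem}\label{lem_gen}
The shears generate $G(M)$.
\end{lem}

\begin{proof}
By Fact~\ref{fact}\,(1) we may assume that $M=\R^n$. After subdividing an
isotopy, it suffices to treat a compactly supported $f=(f^1,\dots,f^n)$ with
$\|Df-I\|\leq1/2$ everywhere. The maps
\[
 g_i(z)=(f^1(z),\dots,f^i(z),z^{i+1},\dots,z^n)\qquad(0\leq i\leq n)
\]
satisfy the same inequality, so they are compactly supported diffeomorphisms. The
map $g_ig_{i-1}^{-1}$ changes only the $i$-th coordinate, and
$f=(g_ng_{n-1}^{-1})\cdots(g_1g_0^{-1})$.
\end{proof}

\begin{lem}\label{lem_split}
Suppose $kp<(k-1)(n-1)$. For $i=1,\dots,k$, let $P_i\subset M$ be closed with
$\dim P_i\leq p$, and let $K_i\subset M-P_i$ be compact. Then for every shear $s$
there are $\tau_1,\dots,\tau_k\in G(M)$ and a factorization $s=s_1\cdots s_k$
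such that
\[
 K_i\subset M-\tau_i(P_i),\qquad s_i\in G(M-\tau_i(P_i))\qquad(i=1,\dots,k).
\]
\end{lem}

\begin{proof}
Let $B=\R^{n-1}\times\R$ be the chart of $s$, and let $\pi:B\to\R^{n-1}$ be the
projection. Take compact cubes $C\subset\Int C'$ in $B$ with $\supp s\subset C$,
and put $A_i=\pi(P_i\cap C')$. These sets are compact.

(1) If $v_1,\dots,v_k\in\R^{n-1}$ and the sets $A_i+v_i$ have a common point $x$,
then
\[
 (v_1,\dots,v_k)=(x-\pi(z_1),\dots,x-\pi(z_k))
 \quad\text{for some } z_i\in P_i\cap B .
\]
The tuples $(x,z_1,\dots,z_k)$ range over countably many $C^1$ manifolds of
dimension at most $(n-1)+kp<k(n-1)$. Hence
\begin{equation}\label{eq_empty}
 (A_1+v_1)\cap\dots\cap(A_k+v_k)=\emptyset
\end{equation}
for almost all $(v_1,\dots,v_k)\in\R^{k(n-1)}$.

(2) Fix a smooth compactly supported function $\rho$ on $B$ which equals $1$ on
$C'$. Let $\tau_i\in G(B)$ be the time-one map of the vector field
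$\rho\cdot(v_i,0)$. If $v_i$ is small, then $\tau_i(P_i)$ is still disjoint from
$K_i$, and $\tau_i^{-1}$ maps $C$ into $C'$ by the translation $(-v_i,0)$. The
latter gives
\begin{equation}\label{eq_proj}
 \pi(\tau_i(P_i)\cap C)\subset A_i+v_i .
\end{equation}
Fix small $v_1,\dots,v_k$ which satisfy \eqref{eq_empty}.

(3) By \eqref{eq_empty} there is a smooth partition of unity
$\lambda_1,\dots,\lambda_k$ on $\R^{n-1}$ such that $\supp\lambda_i$ is disjoint
from $A_i+v_i$. Put $\Lambda_0=0$, $\Lambda_i=\lambda_1+\dots+\lambda_i$ and
\[
 s_i=s[\Lambda_{i-1}]^{-1}\,s[\Lambda_i].
\]
Then $s_1\cdots s_k=s[0]^{-1}s[1]=s$. The isotopy
$s[\Lambda_{i-1}]^{-1}s[\Lambda_{i-1}+t\lambda_i]$, $0\leq t\leq1$, joins $\id$
to $s_i$ and is supported in the compact set $C\cap\pi^{-1}(\supp\lambda_i)$. By
\eqref{eq_proj} this set is disjoint from $\tau_i(P_i)$.
\end{proof}

\subsection{The factorization theorem}\label{subsec_fact} \mbox{}

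\begin{proof}[\bf Proof of Theorem V]
The set
\[
 T=\bigcup_{g\in G(M)}G(M-g(P))
\]
is invariant under conjugation and contains $\id$. We have to show that the set
$T^k$ of products of $k$ elements of $T$ is all of $G(M)$. By Lemma~\ref{lem_gen}
it suffices to show that $fs\in T^k$ whenever $f\in T^k$ and $s$ is a shear.

Write $f=a_1\cdots a_k$ with $a_i\in T$, and put $b_i=a_{i+1}\cdots a_k$, so that
$b_0=f$ and $b_k=\id$. The element $a_i'=b_i^{-1}a_ib_i$ lies in $T$. So it is
joined to $\id$ by an isotopy supported in a compact set $K_i$ which misses some
$P_i=g_i(P)$, $g_i\in G(M)$. Apply Lemma~\ref{lem_split} to these $P_i$, $K_i$
and $s$. Both $a_i'$ and $s_i$ lie in the group $G(M-\tau_i(P_i))$, so
$a_i's_i\in T$. Since $(a_i's_i)^{b_i}=b_{i-1}s_ib_i^{-1}$, we obtain
\[
 fs=b_0\,s_1\cdots s_k\,b_k^{-1}
   =(a_1's_1)^{b_1}\cdots(a_k's_k)^{b_k}\in T^k. \qedhere
\]
\end{proof}

\subsection{A skeleton with thin complement} \mbox{}

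\begin{prop}\label{prop_skeleton}
Suppose $M$ is the interior of a compact $n$-manifold $W$, possibly with
boundary. Then there is a closed set $P\subset M$ such that
$\dim P\leq\lfloor n/2\rfloor$ and $M-P$ is thin in $M$. If $n=2m$ and $W$ has a
handle decomposition without $m$-handles, then we can arrange that
$\dim P\leq m-1$.
\end{prop}

\begin{proof}
Take $\mu$ as in Fact~\ref{fact}\,(4), and let $\xi_t$ $(t\geq0)$ be the flow of
$-\nabla\mu$ for some Riemannian metric on $W$. Cutting off the vector field near
$\partial W$ shows that, on any compact subset of $M$, each $\xi_t$ agrees with
an element of $G(M)$. Put $e=n/2-1/4$ and
\[
 P=\{x\in M\mid\mu(\xi_t(x))\geq e\text{ for all }t\geq0\},\qquad
 Q=\bigcap_{t\geq0}\xi_t(\{\mu\leq e\}).
\]
The set $P$ is closed in $M$. It is the union of the stable manifolds of the
critical points of index $\lambda\geq n/2$, and these have dimension $n-\lambda$.
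This gives both bounds on $\dim P$. The set $Q$ is a decreasing intersection of
compact sets. It is the union of the unstable manifolds of the critical points of
index $<n/2$, so $\dim Q<n/2$.

Let $K\subset M-P$ be compact. The open sets $\{\mu\circ\xi_t<e\}$ increase with
$t$ and cover $K$, so $\xi_{t_0}(K)\subset\{\mu\leq e\}$ for some $t_0$. Then
$\xi_{t_0+t}(K)\subset\xi_t(\{\mu\leq e\})$ lies in any given neighborhood of $Q$
when $t$ is large. By Lemma~\ref{lem_thin}\,(1), $M-P$ is thin.
\end{proof}

\section{Commutator length of diffeomorphism groups}

\subsection{Compact support case} \mbox{}

Suppose a handle decomposition of $M$ is given. A \emph{chain} is a finite
sequence of handles in which consecutive handles meet. For a compact set
$K\subset M$, let $W(K)$ be the union of all chains which start at a handle
meeting $K$ and have strictly decreasing indices. Such a chain has at most $n+1$
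terms, so $W(K)$ is a finite union of handles. With each handle it contains all
those to which that handle is attached. Hence, after rounding corners, $W(K)$ is
a compact manifold with a handle decomposition by these handles, and
$K\subset\Int W(K)$.

\begin{thm}\label{thm_cpt}
Let $M$ be an $n$-manifold without boundary.
\begin{enumerate}
\item If $n\neq2$, then $cld\,G(M)\leq d(n)$.
\item If $n=2m$ and $M$ has a handle decomposition without $m$-handles, then
$cld\,G(M)\leq3$.
\end{enumerate}
In both cases $clbd\,G(M)\leq16n+17$.
\end{thm}

\begin{proof}
A compactly supported isotopy is supported in the interior of a compact
$n$-submanifold $W$. In case (2) we can take $W$ of the form $W(K)$, which has no
$m$-handles. So we may assume that $M=\Int W$. Let $f\in G(M)$.

Suppose $n\geq2$, and take $P$ from Proposition~\ref{prop_skeleton}. The
inequality $kp<(k-1)(n-1)$ holds for the following values.
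\[
\begin{array}{l|c|c|l}
 \text{case} & p & k & \text{inequality}\\ \hline
 n=2m+1\geq3 & m & 3 & 3m<4m\\
 n=2m\geq6 & m & 3 & 3m<4m-2\\
 n=4 & 2 & 4 & 8<9\\
 n=2m,\ \text{no $m$-handles} & m-1 & 2 & 2m-2<2m-1
\end{array}
\]
By Theorem~V we have $f=a_1\cdots a_k$ with $a_i\in G(M-g_i(P))$ and
$g_i\in G(M)$. Each $g_i(P)$ is closed and nowhere dense, and its complement is
thin. Lemma~\ref{lem_basic} gives $cl\,f\leq k+1$ and
$clb\,f\leq4k(n+1)+1\leq16n+17$.

Suppose $n=1$. Then $M$ consists of finitely many lines and circles, and the
lines are balls. On a circle $S$, choose points $x$ and $y\neq x,f(x)$. Some
$a\in G(S-\{y\})$ agrees with $f$ near $x$. Then $a^{-1}f|_S\in G(S-\{x\})$,
because linear interpolation joins any compactly supported diffeomorphism of $\R$
to $\id$. Thus $f\in G(D_1)G(D_2)$ for some $D_1,D_2\in\cB_f(M)$, and
$cl\,f\leq clb\,f\leq4$ by \eqref{eq_ball}.
\end{proof}

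\begin{remark}
For $n=2$, inequality \eqref{eq_count} forces $p=0$. The complement of a finite
set in a closed surface of positive genus is not thin, so the argument stops
there, as it must by \cite{BHW}.
\end{remark}

\subsection{Open manifold case} \mbox{}

\begin{thm}\label{thm_open}
Let $M$ be an open $n$-manifold and put $\mathcal D=\Diff^r(M)_0$.
\begin{enumerate}
\item If $n\neq2$, then $cld\,\mathcal D\leq2d(n)$ and $clb^dd\,\mathcal D<\infty$.
\item If $n=2m$ and $M$ has a handle decomposition without $m$-handles, then
$cld\,\mathcal D\leq6$ and $clb^dd\,\mathcal D<\infty$.
\item If $M$ is the interior of a compact manifold $W$, then
$cld\,\mathcal D\leq\max\{cld\,G(M),2\}+2$. If moreover $clbd\,G(M)<\infty$, then
$clb^dd\,\mathcal D<\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
In each case we choose an exhaustion, write $f\in\mathcal D$ as $gh$ by
Lemma~\ref{lem_shell}, and estimate $g$ and $h$ by \eqref{eq_glue}.

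(1) Take any exhaustion. Every shell is an $n$-manifold without boundary, so
Theorem~\ref{thm_cpt}\,(1) applies to it. Hence each of $g$ and $h$ has
$cl\leq d(n)$ and $clb^d\leq16n+17$.

(2) Choose the exhaustion so that every chain of at most $2n+2$ handles which
meets $M_i$ lies in $\Int M_{i+1}$. Let $\{U_\alpha\}$ be a system of shells and
put $W_\alpha=W(\overline{U}_\alpha)$. If $W_\alpha$ met $W_\beta$ for some
$\alpha<\beta$, then a chain of at most $2n+2$ handles would join
$\overline U_\alpha\subset M_{j_\alpha}$ to
$\overline U_\beta\subset M-\Int M_{j_\alpha+1}$, which is impossible. So the
$W_\alpha$ are disjoint, and being unions of handles they form a locally finite
family. Now $\prod G(U_\alpha)\subset\prod G(\Int W_\alpha)$, and $W_\alpha$ has
no $m$-handles. By the proof of Theorem~\ref{thm_cpt}\,(2) for $W=W_\alpha$, each
of $g$ and $h$ has $cl\leq3$ and $clb^d\leq16n+17$.

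(3) Fix a collar $\partial W\times[0,1)$ and let
$M_i=W-\big(\partial W\times[0,\tfrac1{i+1})\big)$. A shell is diffeomorphic to
$\partial W\times\R$ if it misses $M_1$, and to $M$ otherwise. By
Lemma~\ref{lem_thin} and Lemma~\ref{lem_basic} with $k=1$ and $P_1=\emptyset$,
\[
 cld\,G(\partial W\times\R)\leq2,\qquad clbd\,G(\partial W\times\R)\leq4n+5 .
\]
Hence $cl\,g\leq\max\{cld\,G(M),2\}$ and $cl\,h\leq2$. In the same way,
$clb^dg\leq\max\{clbd\,G(M),4n+5\}$ and $clb^dh\leq4n+5$.
\end{proof}

Theorems \ref{thm_cpt} and \ref{thm_open} prove Theorems I, II and III.

\section{Conjugation-generated norm, boundedness and uniform simplicity}
\label{sec_nu}

\subsection{Conjugation-generated norm} \mbox{}

\begin{lem}\label{lem_nu} \mbox{}
\begin{enumerate}
\item If $M$ is connected, then $\nu_g\leq4\,clb$ on $G(M)$ for every
$g\in G(M)-\{\id\}$.
\item If $M$ is open, then $\nu_g\leq4\,clb^d$ on $\Diff^r(M)_0$ for some
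$g\in\Diff^r(M)_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $g(E)\cap E=\emptyset$ and $x,y$ are supported in $E$. Then
$(x^{-1})^g$ commutes with $x$ and $y$, so $[x,y]=[[x,g],y]$. This is a product
of four conjugates of $g^{\pm1}$. It therefore suffices to show that each pair
$x,y$ allowed in the definition of $clb$ or $clb^d$ can be conjugated, within the
group in question, to a pair supported in such a set $E$.

(1) Since $g\neq\id$, there is a nonempty open set $E$ with
$g(E)\cap E=\emptyset$. Apply (B2).

(2) Take an exhaustion $\{M_i\}$ and put $\Omega=M-\bigcup\partial M_i$. This set
is open and dense, and its components $C$ form a locally finite family of
relatively compact open sets. For each $C$ choose $g_C\in G(C)$ and a nonempty
open set $E_C\subset C$ with $g_C(E_C)\cap E_C=\emptyset$. Put $g=\prod g_C$ and
$E=\bigcup E_C$.

Let $x,y\in\prod G(B_\alpha)$ for a locally finite disjoint family of balls
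$B_\alpha$. By (B2) we may conjugate by an element of $\prod G(B_\alpha)$ so as
to replace each $B_\alpha$ by a smaller ball contained in $\Omega$. Each $C$
contains only finitely many of the new balls. By (B2) again, some element of
$\prod G(C)$ moves the supports of $x$ and $y$ into $E$.
\end{proof}

\subsection{Boundedness and uniform simplicity} \mbox{}

\begin{proof}[\bf Proof of Theorem IV]
(1) By Theorem~\ref{thm_cpt} and Lemma~\ref{lem_nu}\,(1), we have
$\nu_g\leq4(16n+17)$ on $G(M)$ for every $g\neq\id$.

(2) By Theorem~\ref{thm_open}\,(1), (2) and Lemma~\ref{lem_nu}\,(2), the function
$\nu_g$ is bounded on $\Diff^r(M)_0$ for some $g$. Every conjugation-invariant
norm $q$ satisfies $q\leq q(g)\,\nu_g$, and so is bounded.

(3) Let $M=\Int W$. If $G(M)\cong\Diff^r(W,\partial)_0$ is bounded, then the norm
$clb$ is bounded on it. By Theorem~\ref{thm_open}\,(3), $clb^d$ is bounded on
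$\Diff^r(M)_0$, and we conclude as in (2).
\end{proof}

\end{document}
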